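\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\sL}{\sqrt L}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Almost everywhere summability on M\'etivier groups]
{On the critical index for almost everywhere summability on Heisenberg and M\'etivier groups}
\author{Claude}
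\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2\le p\le\infty$ we determine all $\la>0$ for which the Bochner--Riesz means of order $\la$ of a sub-Laplacian on a M\'etivier group converge a.e.\ on $L^p$. The critical index is
$\max\{0,\frac{Q-1}4-\frac Q{2p},\frac{d-1}2-\frac Qp\}$,
where $d$ and $Q$ are the topological and homogeneous dimensions. This is new already for the Heisenberg groups, and improves theorems of Gorges--M\"uller and Horwich--Martini. When the index is positive we also find all Lorentz spaces $L^{p,q}$ on which the means of critical order converge a.e.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be $\R^{d_1}\times\R^{d_2}$, $d_1,d_2\ge1$, with the group law
$$(z,u)(z',u')=(z+z',u+u'+\tfrac12[z,z']),$$
where $[\cdot,\cdot]$ is a skew-symmetric bilinear map. Define $J_\mu$ by $\inn{J_\mu z}{z'}=\inn\mu{[z,z']}$. We always assume that $G$ is a \emph{M\'etivier group}, i.e.\ that $J_\mu$ is invertible for $\mu\ne0$. Examples are the groups of Heisenberg type, where $J_\mu^2=-|\mu|^2I$, and among them the Heisenberg groups $\mathbb H_n$, where $d_1=2n$ and $d_2=1$. Put
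$$d=d_1+d_2,\qquad Q=d_1+2d_2,\qquad \delta_t(z,u)=(tz,t^2u).$$
The left-invariant fields $X_k=\partial_{z_k}+\frac12\inn{[z,e_k]}{\nabla_u}$ give the sub-Laplacian $L=-\sum_{k=1}^{d_1}X_k^2$, and its Bochner--Riesz means are
$$S^\la_tf=(1-t^{-2}L)_+^\la f=f*(t^QK^\la\circ\delta_t).$$

We consider $\la>0$ and $p\ge2$. Let us say that \emph{the means of order $\la$ converge a.e.\ on} the Lorentz space $L^{p,q}$ if $K^\la\in L^{p',q'}$ and if $S^\la_tf\to f$ a.e., as $t\to\infty$, for every $f\in L^{p,q}$. The first requirement only says that the means are defined on this space; see \S\ref{defsect}. As usual $L^{p,p}=L^p$, also for $p=\infty$.

For the Laplacian on $\R^d$ the sharp condition on $L^p$ is $\la>d(\frac12-\frac1p)-\frac12$, by a theorem of Carbery, Rubio de Francia and Vega \cite{crv}; the endpoint was settled by Lee and Seeger \cite{ls}. On $\mathbb H_n$, Gorges and M\"uller \cite{gm} proved a.e.\ convergence on $L^p$ for
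\begin{equation}\label{gmrange}
\la>(d-1)\Big(\frac12-\frac Q{(Q-1)p}\Big).
\end{equation}
Horwich and Martini \cite{hm} treated groups of Heisenberg type, in the smaller range obtained by replacing $Q$ in \eqref{gmrange} with $2Q-d$. They left open whether \eqref{gmrange} suffices on these groups, asked whether $Q$ can even be replaced with $d$, and noted that very little was known about necessary conditions. For M\'etivier groups Singh \cite{singh} recently obtained convergence for $\la>d(\frac12-\frac1p)-\frac12$ when $p$ lies in a Stein--Tomas range determined by the center. For the different problem of norm convergence see Niedorf \cite{niedorf} and M\"uller, Niedorf, Seeger and Stovall \cite{mnss}.

We shall find the exact range. Let $p_0=\frac{2Q}{Q-1}$, $p_1=\frac{2Q}{d_1-1}$, and
$$
\la(p)=\begin{cases}
0,&2\le p\le p_0,\\[2pt]
\frac{Q-1}4-\frac Q{2p},&p_0\le p\le p_1,\\[2pt]
\frac{d-1}2-\frac Qp,&p_1\le p\le\infty.
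\end{cases}
$$
For each $p$ this is the largest of the three expressions.

\begin{theorem}\label{main}
Let $2\le p\le\infty$ and $\la>0$. The means of order $\la$ converge a.e.\ on $L^p(G)$ if and only if $\la>\la(p)$.
\end{theorem}

For $p_0<p<\infty$ the number $\la(p)$ is strictly smaller than the right hand side of \eqref{gmrange}. On $L^8(\mathbb H_1)$, for instance, $2/3$ is lowered to $1/2$. It is also smaller than the Euclidean index $\max\{0,d(\frac12-\frac1p)-\frac12\}$ for $\frac{2d_1}{d_1-1}<p<\infty$, but it is larger for $p_0<p<\frac{2d_1}{d_1-1}$. Thus \eqref{gmrange} suffices on all M\'etivier groups, and $Q$ cannot be replaced with $d$ on any of them.

The two sloping parts of the critical line have different endpoint behavior.

\begin{theorem}\label{endpoint}
Let $p_0<p<\infty$ and $1\le q\le\infty$. The means of order $\la(p)$ converge a.e.\ on $L^{p,q}(G)$ if and only if either $p<p_1$ and $q\le2$, or $p\ge p_1$ and $q=1$.
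\end{theorem}

The positive results come from an estimate for general multipliers. Let $\|x\|\approx|z|+|u|^{1/2}$ be the Carnot--Carath\'eodory distance from $x=(z,u)$ to the origin, $B_R=\{\|x\|\le R\}$, and $B=B_1$. We write $B^2_{s,\infty}$ for the $L^2$-based Besov space of smoothness $s$ on $\R$, and
$$M_hf=\sup_{t\ge1}|h(\sL/t)f|.$$

\begin{theorem}\label{maxthm}
Let $2<p\le\infty$, $\la>0$, and let $h\in B^2_{\la+1/2,\infty}$ be supported in $(\frac12,2)$. Suppose that one of the following holds.

(i) $\la>\la(p)$ and $q=\infty$.

(ii) $\la=\la(p)$, $p<\infty$ and $q=1$.

(iii) $\la=\la(p)$, $p<p_1$ and $q=2$.

\noindent Then the kernel of $h(\sL)$ belongs to $L^{p',q'}$, in case (iii) even to $L^{p',1}$, and
$$\|M_hf\|_{L^2(B)}\lc\|h\|_{B^2_{\la+1/2,\infty}}\|f\|_{L^{p,q}}.$$
\end{theorem}

For $p\ge p_1$ the only obstruction to convergence is the size of $K^\la$ at infinity, as on $\R^d$. For $p<p_1$ the means can be well defined and still diverge.

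\begin{theorem}\label{divthm}
Let $p_0<p<p_1$ and $2<q<\infty$. There is a bounded function $f\in L^{p,q}$ with
$\limsup_{t\to\infty}|S_t^{\la(p)}f(x)|=\infty$ for a.e.\ $x\in G$.
\end{theorem}

Our starting point is an idea of Lee and Seeger \cite[Proposition 3.3 and \S4]{ls}, which refines \cite{crv}. One applies a trace inequality to the dual of the maximal operator, at each frequency separately, so that only the $L^2$ norm of the multiplier enters. One then splits $\widehat h$ dyadically and matches each piece with the region of space on which it acts. On $G$ that region depends also on the central frequency. A wave of frequency $T$ and central frequency $\nu$ follows a helix of radius $r=T/\nu$, and during a time $R\ge r$ it fills only the box $|z|\lc r$, $|u|\lc rR$. We therefore replace the power weights and annuli of \cite{ls} with weights adapted to these boxes. The two nonzero expressions in $\la(p)$ come from $r=R$, with $T=R$ and $T=1$ respectively. The factor $\frac12$ in the middle slope is reminiscent of the halved indices for the Hermite operator \cite{cdhly} and the twisted Laplacian \cite{jlr}.

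Several other ingredients have precedents. Dyadic decompositions in the central frequency are used in \cite{gm,hm,niedorf}. The trace lemmas of \cite{gm,hm} rest on explicit formulas for fractional integration on the dual of $G$. Ours uses the generator of dilations, a device from scattering theory which M\u antoiu \cite{mantoiu} applied to graded groups. Our treatment of the weight $|z|$ follows Hebisch and Zienkiewicz \cite{hz} and Martini \cite{martini}. The test functions are variants of those of Martini and M\"uller \cite{mm}. In Theorem \ref{divthm} we combine them with Besicovitch sets, in the spirit of Fefferman \cite{fefferman}, and with random translations and signs, as in Stein \cite{stein}.

\subsection*{\it This paper.}
In \S\ref{defsect} we construct test functions and obtain necessary conditions for the means to be defined. The trace lemma and the basic weighted inequality are in \S\ref{prel}. Theorem \ref{maxthm} is proved in \S\ref{maxsect}. In \S\ref{concl} we deduce Theorems \ref{main} and \ref{endpoint}, using Theorem \ref{divthm}, whose proof occupies \S\ref{divsect}.

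\section{Test functions and the definition of the means on $L^{p,q}$}\label{defsect}

\subsection*{Standard facts}
Let $U=-i\nabla_u$, and let $Y_k=\partial_{z_k}-\frac12\inn{[z,e_k]}{\nabla_u}$ be the right-invariant fields. The $Y_k$ and the functions of $U$ commute with the $X_l$ and with functions of $L$; also $Y_k$ commutes with functions of $U$. By $X^\alpha$, $Y^\beta$ we mean products of $|\alpha|$, resp.\ $|\beta|$, of these fields. For a bounded Borel function $m$ write $m(\sL)f=f*K_m$. On $\R$ we use $\widehat a(\tau)=\int a(s)e^{-is\tau}ds$. We need the following results.

\smallskip
(F1) $\|K_m\|_2^2=c\int_0^\infty|m(\rho)|^2\rho^{Q-1}d\rho$, see \cite[Proposition 3]{christ}. Factoring $m$ gives $\|K_m\|_\infty\lc\int_0^\infty|m(\rho)|\rho^{Q-1}d\rho$.

(F2) If $m\in\cS(\R)$ is even then $K_m\in\cS(G)$, see \cite{hul}. Hence $\sup_t|m(\sL/t)f|$ is dominated by the Hardy--Littlewood maximal function, and $m(\sL/t)f\to m(0)f$ a.e.\ for $f\in L^1+L^\infty$, see \cite{fs}.

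(F3) The kernel of $\cos(s\sL)$ is supported in $B_{|s|}$, see \cite{melrose}. Hence $\supp K_m\subset B_R$ if $m$ is even and $\supp\widehat m\subset[-R,R]$.

(F4) $\|X^\alpha v\|_2\lc\|L^{|\alpha|/2}v\|_2$, see \cite{folland}. In particular $\||U|v\|_2\lc\|Lv\|_2$.

(F5) For $\operatorname{Re}\zeta>0$ the Fourier transform in $u$ of the kernel of $e^{-\zeta L}$ is
$$(4\pi\zeta)^{-d_1/2}\,{\det}^{1/2}\Big(\frac{\zeta J_\mu}{\sin\zeta J_\mu}\Big)
\exp\Big(-\frac1{4\zeta}\Big\langle\frac{\zeta J_\mu}{\tan\zeta J_\mu}z,z\Big\rangle\Big),$$
see \cite[Proposition 4]{mm}. This equals $(4\pi\zeta)^{-d_1/2}e^{-|z|^2/4\zeta}\,\fb(\zeta,\mu,z)$, where $\fb$ is smooth for $|\zeta|<3$ and small $|\mu|$, and $\fb(0,\mu,z)=1$.

\smallskip
We also record a summation inequality. Let $1<p<\infty$, $V_{n+1}\ge2V_n>0$, $\|g_n\|_\infty\lc V_n^{-1/p}$ and $\|g_n\|_1\lc V_n^{1-1/p}$. Then for $1\le q\le\infty$
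\begin{equation}\label{lacunary}
\Big\|\sum_n|c_ng_n|\Big\|_{L^{p,q}}\lc\|(c_n)\|_{\ell^q}.
\end{equation}
Indeed the nonincreasing rearrangement $g^*$ of the sum satisfies
$$V^{1/p}g^*(V)\lc\sum_n|c_n|\min\{(V/V_n)^{1/p},(V_n/V)^{1/p'}\},$$
and one takes the norm in $L^q(dV/V)$.

\subsection*{Two asymptotic formulas}
Let $\chi\in C_c^\infty(\R^{d_2})$ be supported close to the origin, with inverse Fourier transform $\check\chi$. For a bounded, rapidly decreasing Borel function $m$ on $\R$ and $t\ge2$, let $\cK_t[m]$ be the convolution kernel of $m(L-t^2)\chi(U)$. We first describe one such kernel at distance $t$ from the origin.

\begin{lemma}\label{wkb}
Let $a\in C_c^\infty(\R)$ and $\chi$ be supported sufficiently close to $1$ and $0$, respectively, and put $f_t=t^{d_2+1}\cK_t[\widehat a]\in\cS(G)$. There are $\fa\in C_c^\infty(G\setminus\{0\})$ and a real $\phi\in C_c^\infty(G)$ such that for all $N$
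$$f_t(\delta_tx)=\fa(x)e^{it^2\phi(x)}+O_N\big(t^{-2}(1+\|x\|)^{-N}\big).$$
\end{lemma}

\begin{proof}
We have $\widehat a(L-t^2)=\int a(s)e^{ist^2}e^{-isL}ds$. Letting $\zeta\to is$ in (F5), we see that $\cK_t[\widehat a](\delta_tx)$ is the integral in $(s,\mu)$ of $e^{it^2\Psi(s,\mu;x)}$ against a fixed smooth multiple of $a(s)\chi(\mu)$. The phase is real and
$$\Psi=s+\inn\mu u+\frac{|z|^2}{4s}-\frac s{12}|J_\mu z|^2+O(|\mu|^4|z|^2),$$
the remainder being a quadratic form in $z$ with coefficients smooth in $(s,\mu)$. At $(s,\mu)=(1,0)$ the gradient of $\Psi$ is $(1-|z|^2/4,u)$. It vanishes exactly when $x$ lies in the compact set $\Sigma=\{|z|=2,\,u=0\}$. For these $x$ the Hessian is block diagonal. Its blocks are $2$ and the form $\mu\mapsto-\frac16|J_\mu z|^2$, which is definite by the M\'etivier condition.

By the implicit function theorem there are a ball $W$ about $(1,0)$ and a bounded open set $V\supset\Sigma$, $0\notin V$, such that for $x\in V$ the phase has exactly one critical point in $W$; it is nondegenerate and depends smoothly on $x$. Let $V'\subset V$ be a compact neighborhood of $\Sigma$. If the support of $a\otimes\chi$ is small enough then it lies in $W$, and on it $|\nabla_{s,\mu}\Psi|\gc1+\|x\|^2$ for $x\notin V'$. All $(s,\mu)$-derivatives of $\Psi$ are $O(1+\|x\|^2)$. For $x\notin V'$ we integrate by parts. For $x$ near $V'$ we apply stationary phase with parameters \cite[Theorem 7.7.6]{hormander}, in $d_2+1$ variables and with large parameter $t^2$. The leading coefficient vanishes outside $V'$, and $\phi$ is an extension of the critical value.
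\end{proof}

On bounded sets the kernels look like Euclidean spherical waves in $z$.

\begin{lemma}\label{local}
Uniformly for $x=(z,u)$ in a compact set,
$$\cK_t[m](x)=\frac{t^{d_1-2}}{2(2\pi)^{d_1}}\Big[\check\chi(u)\int_\R m\,d\tau\int_{S^{d_1-1}}e^{it\inn z\theta}d\theta+O\big(t^{-1}(1+t|z|)^{-\frac{d_1-1}2}\big)\Big].$$
\end{lemma}

\begin{proof}
The inverse Fourier transform of $m$ is smooth. Let $a_0\in C_c^\infty(-1,1)$ agree with it near $0$. Then $m=\widehat{a_0}+m_1$, where $m_1$ is rapidly decreasing and all its moments vanish.

To compute $\cK_t[\widehat{a_0}]$ we insert the factor $e^{-\eps L}$ and use (F5) with $\zeta=\eps+is$, writing the Euclidean heat kernel as a Fourier integral. We integrate first in $s$ and then let $\eps\to0$. This gives
$$\cK_t[\widehat{a_0}](x)=\frac1{(2\pi)^{d_1}}\int\widehat{a_x}(|\xi|^2-t^2)e^{i\inn z\xi}d\xi
=\frac1{2(2\pi)^{d_1}}\int_0^\infty\widehat{a_x}(\tau-t^2)I(\tau)\,d\tau,$$
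where $I(\tau)=\tau^{d_1/2-1}\int_{S^{d_1-1}}e^{i\sqrt\tau\inn z\theta}d\theta$ and
$$a_x(s)=a_0(s)(2\pi)^{-d_2}\int\fb(is,\mu,z)\chi(\mu)e^{i\inn\mu u}d\mu.$$
The $a_x$ form a bounded set in $C_c^\infty$, and $\int\widehat{a_x}=2\pi a_x(0)=\check\chi(u)\int m$. For $|\tau-t^2|\le t^2/2$ we have $|I'(\tau)|\lc t^{d_1-3}(1+t|z|)^{-(d_1-1)/2}$, and the other $\tau$ contribute $O(t^{-N})$. Replacing $I(\tau)$ with $I(t^2)$ yields the asserted expansion for this term.

It remains to show that $\cK_t[m_1](x)=O(t^{-N})$. Let $K^0$ be the kernel of $\one_{[0,1]}(L)$. By homogeneity the kernel of $\one_{[0,\tau]}(L)\chi(U)$ is
$$\Theta(\tau,x)=\tau^{d_1/2}\int\check\chi(u-v/\tau)K^0(\sqrt\tau z,v)\,dv.$$
By (F1) and (F2), $K^0\in L^2$ and $K^0=K^0*g$ for some $g\in\cS$. So all $X^\alpha K^0$ are bounded. As $(\rho z,v)=(0,v)(\rho z,0)$, this gives $|\partial_\rho^n[K^0(\rho z,v)]|\lc|z|^n$. Moreover $\partial_\tau^n[\check\chi(u-v/\tau)]$ has $L^1(dv)$ norm $O(\tau^{d_2-n})$. Hence $|\partial_\tau^n\Theta|\lc\tau^{(Q-n)/2}$ for $\tau\ge1$. By (F1),
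$$\cK_t[m_1](x)=\int_{|\tau-t^2|\le t^2/2}m_1(\tau-t^2)\,\partial_\tau\Theta(\tau,x)\,d\tau+O(t^{-N}).$$
Expand $\partial_\tau\Theta$ about $t^2$ with a remainder of order $n$. The Taylor polynomial contributes $O(t^{-N})$ because the moments vanish, and the remainder contributes $O(t^{Q-n-1})$. Since $n$ is arbitrary we are done.
\end{proof}

From now on the functions $a$, $\chi$ defining $f_t$ are nonnegative and not identically zero. We have $S^\la_tf_t=t^{d_2+1-2\la}\cK_t[m]$ with $m(\tau)=(-\tau)_+^\la\widehat a(\tau)$, and
$$\int m\,d\tau=\Gamma(\la+1)e^{i\pi(\la+1)/2}\int a(s)s^{-\la-1}ds\ne0.$$
Thus, with $c_\la\neq0$ and uniformly on compact sets,
\begin{equation}\label{Sft}
S^\la_tf_t(z,u)=c_\la t^{d-1-2\la}\Big[\check\chi(u)\int_{S^{d_1-1}}e^{it\inn z\theta}d\theta+O\big(t^{-1}(1+t|z|)^{-\frac{d_1-1}2}\big)\Big].
\end{equation}

\subsection*{A necessary condition}
If $K^\la\in L^{p',q'}$ then the integral defining $S_t^\la f(x)$ converges absolutely for all $f\in L^{p,q}$, $t>0$ and $x\in G$, and
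\begin{equation}\label{functional}
|S_1^\la f(0)|\lc\|f\|_{L^{p,q}},\qquad f\in\cS(G).
\end{equation}
As in \cite[Lemma 2.1]{ls}, \eqref{functional} is forced as soon as $S_1^\la$ has a continuous extension $L^{p,q}\to\cS'$. To see this, pair $S_1^\la f$ with the Schwartz kernel of $\eta(L)$, where $\eta\in C_c^\infty$ equals $1$ on $[0,1]$.

\begin{proposition}\label{nec}
Let $2\le p<\infty$ and $1\le q\le\infty$, or let $p=q=\infty$. If \eqref{functional} holds then $\la\ge\frac{d-1}2-\frac Qp$, and equality is possible only for $q=1$.
\end{proposition}

\begin{proof}
Let $g_t=t^{-2Q/p}f_t\circ\delta_{1/t}$. By Lemma \ref{wkb}, $\|g_t\|_\infty\lc V^{-1/p}$ and $\|g_t\|_1\lc V^{1-1/p}$ with $V=t^{2Q}$, so that $\|g_t\|_{L^{p,q}}\lc1$. By \eqref{Sft},
$$S_1^\la g_t(0)=t^{-2Q/p}S^\la_tf_t(0)=(c+o(1))\,t^{d-1-2\la-2Q/p},\qquad c\neq0.$$
This gives the first assertion. In the case of equality we test \eqref{functional} on $\sum_{n=1}^Mg_{2^n}$. The left hand side is $(|c|+o(1))M$, and the right hand side is $O(M^{1/q})$. For $p<\infty$ the latter bound is \eqref{lacunary}. For $p=\infty$ it follows from Lemma \ref{wkb}, since $\fa$ has compact support in $G\setminus\{0\}$. Hence $q=1$.
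\end{proof}

\section{A trace lemma and the basic estimate}\label{prel}
In this section $\chi$ is any function in $C_c^\infty(\R^{d_2})$, and constants may depend on it. For $\nu>0$ put
$$P_\nu=\chi(U/\nu),\qquad\vartheta(\nu)=\min\{1,\nu\}^{d_2/2}.$$
Fix a real even $\psi_0\in\cS(\R)$ with $\supp\widehat{\psi_0}\subset[-1,1]$ and $\psi_0\ge1$ on $[0,1]$. Let $\psi(\rho)=\rho^2\psi_0(\rho/2)$ and $\psi_1(\rho)=\rho\psi'(\rho)$. Both vanish at $0$ and have Fourier transforms supported in $[-1,1]$, and $\psi>0$ on $(0,2]$.

\subsection*{Weights and Lorentz spaces}
Define
$$\omega_{r,R}(z,u)=1+\frac{|z|}r+\frac{|u|}{rR}.$$

\begin{lemma}\label{emb}
Let $2<p<\infty$ and $1\le q\le\infty$, or let $p=q=\infty$. Put $\sigma=\frac12-\frac1p$ and $c_f(V)=V^{-\sigma}(\int_0^Vf^*(s)^2ds)^{1/2}$. Then for $N\ge d$
$$\|\omega_{r,R}^{-N}f\|_2\lc V^\sigma c_f(V),\qquad V=r^dR^{d_2}.$$
Moreover $\sup_Vc_f(V)\lc\|f\|_{L^{p,\infty}}$ and $\|(c_f(2^n))_{n\in\mathbb Z}\|_{\ell^q}\lc\|f\|_{L^{p,q}}$.
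\end{lemma}

\begin{proof}
The set $\{\omega_{r,R}\le2^n\}$ has measure $O(2^{nd}V)$. The integral of $|f|^2$ over it is therefore $\lc2^{nd}\int_0^V(f^*)^2$, and we sum in $n\ge0$. The other assertions follow from $c_f(2^n)\le\sum_{m<n}2^{(m-n)\sigma}2^{m/p}f^*(2^m)$, since $\sigma>0$.
\end{proof}

\subsection*{A trace inequality based on dilations}
Let $E_\rho=\one_{[0,\rho]}(\sL)$; by (F1), $E_0=0$. The unitary operators $D_\rho g=\rho^{Q/2}g\circ\delta_\rho$ have the generator
$$\cA=\inn z{\nabla_z}+2\inn u{\nabla_u}+Q/2,$$
and $E_\rho=D_\rho E_1D_\rho^{-1}$. Hence, for $g,g'\in\cS$, the function $\inn{E_\rho g}{g'}$ is smooth in $\rho>0$, with derivative
$$e_\rho(g,g')=-\rho^{-1}\big(\inn{E_\rho\cA g}{g'}+\inn{E_\rho g}{\cA g'}\big).$$
Writing $e_\rho(g)=e_\rho(g,g)$ we get
\begin{equation}\label{density}
0\le e_\rho(g)\le2\rho^{-1}\|g\|_2\|\cA g\|_2.
\end{equation}
By the spectral theorem and sesquilinearity, finite sums satisfy
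\begin{equation}\label{polar}
\Big\|\sum_\ell m_\ell(\sL)g_\ell\Big\|_2^2=\int_0^\infty e_\rho\Big(\sum_\ell m_\ell(\rho)g_\ell\Big)d\rho.
\end{equation}
This is our substitute for polar coordinates on the Fourier side.

\begin{lemma}\label{trace}
For smooth $g$ supported in $B$,
$$e_\rho(P_\nu Y^\beta g)\lc_\beta\rho^{-1}(1+\rho+\nu)^{2|\beta|+1}\vartheta(\nu)^2\|g\|_2^2.$$
If $0\notin\supp\chi$ there is $c>0$ such that the left hand side vanishes for $\rho^2<c\nu$.
\end{lemma}

\begin{proof}
The operator $P_\nu$ is convolution in $u$ with $\nu^{d_2}\check\chi(\nu\cdot)$. We apply Young's inequality in $u$, with this kernel in $L^2$ if $\nu\le1$ and in $L^1$ if $\nu>1$. This shows that
\begin{equation}\label{young}
\|(1+|u|)^NP_\nu v\|_2\lc_N(1+\nu^{-1})^N\vartheta(\nu)\|v\|_2\quad\text{if }\supp v\subset B_2.
\end{equation}
Let $v=\psi_0(\sL/(1+\rho))g$. By (F3) and (F4), $\supp v\subset B_2$ and $\|X^\alpha v\|_2\lc(1+\rho)^{|\alpha|}\|g\|_2$. A differential operator $D$ of order $n$ with polynomial coefficients is a finite sum of terms $U^\gamma\circ\mathfrak p\,X^\alpha$, with polynomials $\mathfrak p$ and $|\gamma|+|\alpha|\le n$. We absorb $\nu^{-|\gamma|}U^\gamma$ into $P_\nu$ and use \eqref{young} with $N=0$ to get
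$$\|P_\nu Dv\|_2\lc_D(1+\rho+\nu)^n\vartheta(\nu)\|g\|_2.$$
The commutator of $\cA$ and $P_\nu$ equals $\widetilde\chi(U/\nu)$ for a fixed $\widetilde\chi\in C_c^\infty$. So the same bound holds for $\cA P_\nu Dv$, with $n+1$ in place of $n$. Since
$$e_\rho(P_\nu Y^\beta v)=\psi_0(\tfrac\rho{1+\rho})^2e_\rho(P_\nu Y^\beta g)\ge e_\rho(P_\nu Y^\beta g),$$
the inequality follows from \eqref{density}.

If $0\notin\supp\chi$, then $w=E_\rho P_\nu Y^\beta g$ satisfies $\nu\|w\|_2\lc\||U|w\|_2\lc\rho^2\|w\|_2$ by (F4). Hence $w=0$ for $\rho^2<c\nu$.
\end{proof}

\subsection*{A weighted maximal inequality}

\begin{proposition}\label{basic}
Let $T,R\ge1$, $\nu\ge T/R$ and $r=\max\{1,T/\nu\}$. Assume that $\nu=T/R$ or $0\notin\supp\chi$. Let $\varphi\in L^2(\R)$ be even, with $\supp\widehat\varphi\subset[-TR,TR]$, and put
$$\Lambda=(T+\nu)^{1/2}\vartheta(\nu)\|\varphi\|_2.$$
Then for $f\in L^2$ and all integers $N\ge1$,
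$$\Big\|\sup_{T\le t\le2T}|(\psi\varphi)(\sL/t)P_\nu f|\Big\|_{L^2(B)}\lc_N\Lambda\,(1+\nu T^{-2})^{-N}\|\omega_{r,R}^{-N}f\|_2.$$
\end{proposition}

\begin{proof}
By (F1) the function under the supremum is continuous in $t$. So it suffices to consider finitely many $t_\ell\in[T,2T]$. We dualize, and replace $\varphi,\chi$ with their conjugates. Let $g_\ell$ be smooth and supported in $B$, with $\|\sum_\ell|g_\ell|\|_2\le1$. We have to prove
\begin{equation}\label{dual}
\|\omega_{r,R}^Nv\|_2\lc\Lambda(1+\nu T^{-2})^{-N},\qquad v=\sum_\ell(\psi\varphi)(\sL/t_\ell)P_\nu g_\ell.
\end{equation}
For any functions $m_\ell$ of one variable, Minkowski's inequality gives
\begin{equation}\label{mink}
\int\Big\|\sum_\ell|m_\ell(\rho)g_\ell|\Big\|_2^2d\rho\le\max_\ell\int|m_\ell(\rho)|^2d\rho.
\end{equation}

We realize $v$ through a wave equation. With $a_\ell(s)=\pi^{-1}t_\ell\widehat\varphi(t_\ell(R-s))$,
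$$\varphi(\rho/t_\ell)=\int_0^Ra_\ell(s)\cos((R-s)\rho)\,ds,\qquad\|a_\ell\|_2^2\lc T\|\varphi\|_2^2.$$
For $0\le\tau\le R$ define
$$\Phi(\tau)=P_\nu\sum_\ell a_\ell(\tau)\psi(\sL/t_\ell)g_\ell,\qquad
w(\tau)=\int_0^\tau\frac{\sin((\tau-s)\sL)}{\sL}\Phi(s)\,ds.$$
These are Schwartz functions on $G$, and $(\partial_\tau^2+L)w=\Phi$ with zero initial data. Put $w_0=\partial_\tau w$ and $w_k=X_kw$ for $1\le k\le d_1$. Then $v=w_0(R)$.

\smallskip
\noindent{\it Unweighted bounds.} Both $w_0(\tau)$ and $\sL w(\tau)$ have the form $\sum_\ell m_\ell(\sL)P_\nu g_\ell$. Here
$$m_\ell(\rho)=\psi(\rho/t_\ell)\int_0^\tau a_\ell(s)\cos((\tau-s)\rho)\,ds$$
in the first case, and the cosine becomes a sine in the second. By Plancherel's theorem the integral has $L^2(d\rho)$ norm $O(T^{1/2}\|\varphi\|_2)$. Also $\rho^{-1}\psi(\rho/t_\ell)^2\lc_MT^{-1}(1+\rho/T)^{-M}$ for all $M$. Hence (F4), \eqref{polar}, Lemma \ref{trace} and \eqref{mink} give, for $0\le k\le d_1$,
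\begin{equation}\label{XY}
\begin{aligned}
\|X^\alpha Y^\beta w_k(\tau)\|_2^2
&\lc\vartheta(\nu)^2\max_\ell\int_0^\infty\rho^{2|\alpha|-1}(1+\rho+\nu)^{2|\beta|+1}|m_\ell(\rho)|^2d\rho\\
&\lc(T+\nu)^{2|\alpha|+2|\beta|}\Lambda^2.
\end{aligned}
\end{equation}
If $\nu>T^2$ then $0\notin\supp\chi$, and the integral may be restricted to $\rho^2\ge c\nu$. So in all cases $\|v\|_2\lc\Lambda(1+\nu T^{-2})^{-2N}$. Since $\|\omega_{r,R}^Nv\|_2^2\le\|\omega_{r,R}^{2N}v\|_2\|v\|_2$, \eqref{dual} will follow once we show $\|\omega_{r,R}^Nv\|_2\lc_N\Lambda$ for all $N\ge1$.

\smallskip
\noindent{\it The weight $|z|$.} We claim that
\begin{equation}\label{first}
\||z|^Nw_k(\tau)\|_2\lc r^N\Lambda,\qquad0\le k\le d_1,\quad0\le\tau\le R.
\end{equation}
If $\nu=T/R$ then $r=R$. By (F3), and since $P_\nu$ acts only in $u$, $w(\tau)$ is supported where $|z|\lc R$. So \eqref{XY} applies. Otherwise take the Fourier transform in $u$. It turns $X_l-Y_l$ into multiplication by $i\inn{J_\mu z}{e_l}$. On the support of $\chi(\cdot/\nu)$ we have $|J_\mu z|\gc\nu|z|$, by the M\'etivier condition. Hence
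$$\||z|^Nw_k\|_2\lc\nu^{-N}\sum_{|\alpha|+|\beta|=N}\|X^\alpha Y^\beta w_k\|_2\lc(1+T/\nu)^N\Lambda,$$
which is \eqref{first}.

\smallskip
\noindent{\it The weight $|u|$.} Let $W=|u|/(rR)$ and $\cE(\tau)=\sum_{k=0}^{d_1}\|W^Nw_k(\tau)\|_2^2$. Integration by parts gives, for a.e.\ $\tau$,
$$\cE'=2\operatorname{Re}\int W^{2N}\Phi\,\overline{w_0}\,dx-2\operatorname{Re}\sum_{k\ge1}\int X_k(W^{2N})\,w_k\overline{w_0}\,dx.$$
Now $|X_k(W^{2N})|\lc R^{-1}W^{2N-1}|z|/r\lc R^{-1}(W^{2N}+(|z|/r)^{2N})$. Thus by \eqref{first}
\begin{equation}\label{gronwall}
\cE'(\tau)\le CR^{-1}(\cE(\tau)+\Lambda^2)+R\|W^N\Phi(\tau)\|_2^2.
\end{equation}
For the last term we use \eqref{young} with $1+\nu^{-1}\le2r$, and then the dual of the $L^2$ maximal inequality from (F2). We obtain
$$\|W^N\Phi(\tau)\|_2\lc R^{-N}\vartheta(\nu)\Big\|\sum_\ell|a_\ell(\tau)g_\ell|\Big\|_2.$$
By \eqref{mink} the integral over $[0,R]$ of the last term in \eqref{gronwall} is $\lc R^{1-2N}\Lambda^2\le\Lambda^2$. As $\cE(0)=0$, Gronwall's inequality yields $\cE(R)\lc\Lambda^2$. Together with \eqref{XY} and \eqref{first} this shows $\|\omega_{r,R}^Nv\|_2\lc\Lambda$.
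\end{proof}

A second factor $\psi$ provides orthogonality between different values of $T$. Put
$$\cG_T^{r,R}(f)=\Big(\int_T^{2T}\big(\|\omega_{r,R}^{-N}\psi(\sL/s)f\|_2^2+\|\omega_{r,R}^{-N}\psi_1(\sL/s)f\|_2^2\big)\frac{ds}s\Big)^{1/2}.$$

\begin{lemma}\label{orth}
Under the assumptions of Proposition \ref{basic},
\begin{equation}\label{basic2}
\Big\|\sup_{T\le t\le2T}|(\psi^2\varphi)(\sL/t)P_\nu f|\Big\|_{L^2(B)}\lc\Lambda\,(1+\nu T^{-2})^{-N}\cG_T^{r,R}(f).
\end{equation}
Moreover, for all $r,R\ge1$,
\begin{equation}\label{LP}
\sum_{k\ge0}\cG_{2^k}^{r,R}(f)^2\lc\|\omega_{r,R}^{-N}f\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
For fixed $t$ and $x$ let $F(s)=(\psi\varphi)(\sL/t)P_\nu\psi(\sL/s)f(x)$. Then $|F(t)|\lc\int_T^{2T}(|F(s)|+|sF'(s)|)\frac{ds}s$. Take the supremum in $t$ and apply Proposition \ref{basic} for each $s$ to get \eqref{basic2}. Next, (F3) and the spectral theorem give
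$$\int_1^\infty\|\psi(\sL/s)f\|_{L^2(xB)}^2\frac{ds}s\lc\|f\|^2_{L^2(xB_2)},$$
and likewise for $\psi_1$. Multiply by $\omega_{r,R}(x)^{-2N}$ and integrate in $x$. Since $r,R\ge1$ we have $\omega_{r,R}(xy)\approx\omega_{r,R}(x)$ for $y\in B_2$, and \eqref{LP} follows.
\end{proof}

\section{Proof of Theorem \ref{maxthm}}\label{maxsect}
We normalize $\|h\|_{B^2_{\la+1/2,\infty}}=1$, and assume until the last subsection that $f\in L^2\cap L^{p,q}$. Put
$$\sigma=\tfrac12-\tfrac1p,\qquad a=Q\sigma-\tfrac12-\la,\qquad\kappa=\la+\tfrac12-d_2\sigma.$$
For $\la>0$ the condition $\la\ge\la(p)$ is equivalent to
\begin{equation}\label{gap}
\eta:=\min\{\la,d_2/2\}-a\ge0,
\end{equation}
and $\la>\la(p)$ is equivalent to $\eta>0$. Also $\kappa>0$, since $\la\ge\frac Q2\sigma-\frac14$.

\subsection*{Decomposition in time and central frequency}
Let $\varphi=h(|\cdot|)/\psi^2$. A dyadic partition of $\widehat\varphi$ gives $\varphi=\sum_{j\ge0}\varphi_j$, where $\varphi_j$ is even and
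$$\supp\widehat{\varphi_j}\subset[-2^j,2^j],\qquad\|\varphi_j\|_2\lc2^{-j(\la+1/2)}.$$
Let $h_j=\psi^2\varphi_j$. By (F1), $h(\sL/t)f=\sum_jh_j(\sL/t)f$ pointwise. The norms of $h_j$ and $2^{-j}\rho h_j'$ in $L^2(d\rho/\rho)$ are $O(\|\varphi_j\|_2)$. The inequality $\sup_t|F(t)|^2\le2\int_0^\infty|FF'|\,dt$, for $F(0+)=0$, and the spectral theorem therefore give
\begin{equation}\label{L2max}
\big\|\sup_{t>0}|h_j(\sL/t)f|\big\|_2\lc2^{-j\la}\|f\|_2.
\end{equation}

Let $T=2^k$, $k\ge0$, and $T\le t\le2T$. Put $R=2^j/T$. By (F3) the kernel of $h_j(\sL/t)$ is supported in $B_{R+2}$. On $B$ the terms with $R<1$ thus depend only on $f\one_{B_3}$. By \eqref{L2max} their total contribution to $\|M_hf\|_{L^2(B)}$ is
$$\lc\sum_j2^{-j\la}\|f\|_{L^2(B_3)}\lc\|f\|_{L^{p,\infty}}.$$

Now let $R\ge1$. Fix $\chi_0\in C_c^\infty(\R^{d_2})$ equal to $1$ near $0$. For dyadic $\nu\ge T/R$ define $P_\nu$ with $\chi=\chi_0$ if $\nu=T/R$, and with $\chi=\chi_0-\chi_0(2\,\cdot)$ otherwise. Then $\sum_\nu P_\nu f=f$ in $L^2$. Put
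$$M_{T,R,\nu}f=\sup_{T\le t\le2T}|h_j(\sL/t)P_\nu f|,\qquad2^j=TR.$$
It remains to estimate
$$\cM_1f=\sup_{T\ge1}\sum_{R\ge1}\ \sum_{T/R\le\nu\le T}M_{T,R,\nu}f,\qquad
\cM_2f=\sum_{T,R\ge1}\ \sum_{\nu>T}M_{T,R,\nu}f,$$
where all parameters are dyadic. The first operator determines the critical index, and for the second there is room to spare.

\subsection*{Estimates for $\cM_1$}
Write $T=2^k$, $r=T/\nu=2^l$ and $R=2^{l+n}$, with $k,l,n\ge0$. By \eqref{basic2} with $N=d$,
$$\|M_{T,R,\nu}f\|_{L^2(B)}\lc T^{-\la}R^{-\la-1/2}\vartheta(T/r)\,\cG_T^{r,R}(f).$$
The number $V$ of Lemma \ref{emb} is $2^{Ql+d_2n}$, and $R^{-\la-1/2}V^\sigma=2^{la-n\kappa}$. With $\gamma_{k,l,n}=V^{-\sigma}\cG_T^{r,R}(f)$ we obtain
\begin{equation}\label{matrix}
\|M_{T,R,\nu}f\|_{L^2(B)}\lc2^{-n\kappa}b_{k,l}\gamma_{k,l,n},\qquad b_{k,l}=2^{la-k\la-(l-k)_+d_2/2}.
\end{equation}
By \eqref{LP} and Lemma \ref{emb},
$$\Big(\sum_k\gamma_{k,l,n}^2\Big)^{1/2}\lc c_f(2^{Ql+d_2n}).$$
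We have $b_{k,l}\le2^{-l\eta}$, with $\eta$ as in \eqref{gap}. Replacing the supremum in $k$ with an $\ell^2$ norm, we get
\begin{equation}\label{M1sum}
\|\cM_1f\|_{L^2(B)}\lc\sum_{l,n\ge0}2^{-n\kappa-l\eta}c_f(2^{Ql+d_2n}).
\end{equation}
By Lemma \ref{emb} this is $\lc\|f\|_{L^{p,\infty}}$ in case (i), where $\eta>0$, and $\lc\|f\|_{L^{p,1}}$ in case (ii).

In case (iii) we have $0<a=\la<d_2/2$. Hence $b_{k,l}\le2^{-\eps|k-l|}$ with $\eps=\min\{\la,d_2/2-\la\}$, and by Young's inequality
$$\|\cM_1f\|_{L^2(B)}\lc\sum_n2^{-n\kappa}\Big(\sum_k\Big[\sum_l2^{-\eps|k-l|}c_f(2^{Ql+d_2n})\Big]^2\Big)^{1/2}\lc\|f\|_{L^{p,2}}.$$
Note that in this case the terms with $k=0$ alone contribute $O(\|f\|_{L^{p,\infty}})$.

\subsection*{Estimates for $\cM_2$}
Fix $T$, $R$ and $\nu>T$, and write $M=M_{T,R,\nu}$. Let
$$\varrho=\max\{T/\nu,1/T\},\qquad H=1+\varrho R,\qquad Z=1+\nu T^{-2}.$$
Then $T^{-1}\le\varrho\le1$ and $\nu/T\le Z/\varrho$.

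\begin{lemma}\label{small}
For every $\eps>0$ and all large $N$,
\begin{align}
\|Mf\|_{L^2(B)}&\lc_\eps(TR)^{\eps-\la}H^{-1/2}Z^{-1}\|f\|_2,\label{near}\\
\|Mf\|_{L^2(B)}&\lc_NT^QZ^{-1}\|\omega_{1,H}^{-N}f\|_2.\label{far}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{orth} the norm of $M:L^2\to L^2(B)$ is at most
$$C_N(TR)^{-\la}(\varrho R)^{-1/2}Z^{-N}$$
for every $N$. This gives \eqref{near} when $\varrho R\ge1$. By \eqref{L2max} the norm is also $O((TR)^{-\la})$. When $\varrho R<1$ we use $(\varrho R)^{-1}\le T$ and take a weighted geometric mean of the two bounds, with a small weight on the first and $N$ large. This proves \eqref{near}.

For \eqref{far} we dilate $B_\varrho$ to $B$. The parameters become
$$T'=\varrho T\ge1,\qquad R'=R/\varrho\ge1,\qquad\nu'=\varrho^2\nu\ge T',$$
so that $r'=1$, while $TR$ and $Z$ do not change. Also $T'+\nu'\le2T^2Z$. Lemma \ref{orth} and left invariance give
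$$\|Mf\|_{L^2(xB_\varrho)}\lc TZ^{-1}\|\omega_{\varrho,R}(x^{-1}\cdot)^{-N}f\|_2.$$
Let $x\in B$, $x'=(z',u')$ and $w=\omega_{\varrho,R}(x^{-1}x')$. By the group law $|z'|\lc1+\varrho w\lc w$ and $|u'|\lc1+|z'|+\varrho Rw\lc Hw$. Thus $\omega_{1,H}(x')\lc w$. We cover $B$ by $O(\varrho^{-Q})=O(T^Q)$ balls $xB_\varrho$ with $x\in B$, and sum the squares.
\end{proof}

We apply \eqref{near} to the part of $f$ where $\omega_{1,H}\le(TR)^\eps$. This set has measure $O((TR)^{\eps d}H^{d_2})$. To the remaining part we apply \eqref{far} and Lemma \ref{emb}. The result is
$$\|Mf\|_{L^2(B)}\lc\Big[(TR)^{(d+1)\eps-\la}H^{d_2\sigma-\frac12}+T^Q(TR)^{-\eps(N-d)}H^{d_2\sigma}\Big]Z^{-1}\|f\|_{L^{p,\infty}}.$$
As $1\le H\le2TR$, we have $(TR)^{-\la}H^{d_2\sigma-1/2}\lc(TR)^{-\min\{\la,\kappa\}}$. If $\eps$ is small and then $N$ is large, the bracket is $O((TR)^{-\eps})$. Since $\sum_{\nu>T}Z^{-1}\lc1+\log T$, we find in all three cases
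\begin{equation}\label{M2sum}
\|\cM_2f\|_{L^2(B)}\lc\sum_{T,R}(1+\log T)(TR)^{-\eps}\|f\|_{L^{p,\infty}}\lc\|f\|_{L^{p,\infty}}.
\end{equation}

\subsection*{Passage to general $f$}
The maximal inequality is now proved for $f\in L^2\cap L^{p,q}$. Apply it to $h/\psi$. Since $K_\psi\in L^2$ is supported in $B$,
$$|f*K_h(0)|\le\|K_\psi\|_2\,\|(h/\psi)(\sL)f\|_{L^2(B)}\lc\|f\|_{L^{p,q}}$$
for all bounded $f$ with compact support. Hence $K_h\in L^{p',q'}$. Only $k=0$ is needed here, so in case (iii) we may use the $L^{p,\infty}$ norm and get $K_h\in L^{p',1}$.

For $f\in L^{p,q}$ the integrals defining $h(\sL/t)f(x)$ therefore converge absolutely, and $M_hf\le\liminf_nM_h(f\one_{B_n})$. Fatou's lemma finishes the proof. \qed

\section{Proofs of the convergence theorems}\label{concl}

\begin{lemma}\label{conv}
Let $h,\la,p,q$ be as in Theorem \ref{maxthm}, or let $h,\la$ be as there and $p=q=2$. Then $h(\sL/t)f\to0$ a.e., as $t\to\infty$, for all $f\in L^{p,q}$.
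\end{lemma}

\begin{proof}
For $f\in L^2$ this follows from \eqref{L2max}, since $E_\rho f\to f$ in $L^2$ and $h(\sL/t)E_\rho f=0$ for $t>2\rho$. Now let $p>2$. By left invariance it suffices to prove convergence on $B$. As $f\one_{B_n}\in L^2$, we need only show that
$$\lim_{n\to\infty}\|M_h(f\one_{G\setminus B_n})\|_{L^2(B)}=0.$$
For $q<\infty$ this is immediate from Theorem \ref{maxthm}. In case (i), observe that for a function vanishing on $B_n$ all terms in \S\ref{maxsect} with $R<n-3$ vanish on $B$. They can be dropped before decomposing in $\nu$. What remains is bounded by $\|f\|_{L^{p,\infty}}$ times tails of the convergent numerical series in \eqref{M1sum} and \eqref{M2sum}, and these tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{endpoint}]
For $\rho\ge0$ write $(1-\rho^2)_+^\la=m_0(\rho)+h(\rho)$, where $m_0\in C_c^\infty(\R)$ is even, $m_0(0)=1$, and $h$ is supported in $(\frac12,2)$. Then $|\widehat h(\tau)|\lc(1+|\tau|)^{-\la-1}$, so $h\in B^2_{\la+1/2,\infty}$. Sufficiency in both theorems follows from (F1), (F2), Theorem \ref{maxthm}, Lemma \ref{conv} and the inclusions between Lorentz spaces.

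Necessity in Theorem \ref{endpoint} follows from Proposition \ref{nec} if $p\ge p_1$, and from Theorem \ref{divthm} if $p<p_1$.

Finally let $0<\la\le\la(p)$. If $p\ge p_1$ then $K^\la\notin L^{p'}$, by Proposition \ref{nec}. If $p<p_1$ then $\la=\la(\tilde p)$ for some $\tilde p\in(p_0,p]$. Theorem \ref{divthm}, with both exponents equal to $\tilde p$, gives $f\in L^{\tilde p}\cap L^\infty\subset L^p$ whose means of order $\la$ diverge a.e.
\end{proof}

\section{The divergence example}\label{divsect}
We now prove Theorem \ref{divthm}. Let $p_0<p<p_1$, $\la=\la(p)$ and $S_t=S_t^\la$. By Theorem \ref{maxthm} and (F2), $K^\la\in L^{p',1}$, so $S_t$ is defined on every $L^{p,q}$. The choice of $\la$ means that
\begin{equation}\label{exponent}
d-1-2\la-Q/p=(d_1-1)/2.
\end{equation}

\subsection*{Concentration on a small set}
We cut the wave $f_t$ into angular sectors and translate them. At distance $t$ the sectors stay essentially disjoint, while near the origin they overlap heavily.

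We use the Perron tree construction \cite[\S7.2]{falconer}. Fix a triangle $\Delta\subset\R^2$ with a vertex at $0$. For every $\eps>0$, one can divide $\Delta$ by finitely many rays from $0$ into triangles $\Delta_\ell$, and find vectors $z_\ell$ bounded independently of $\eps$, such that $|\bigcup_\ell(z_\ell+\Delta_\ell)|<\eps$.

\begin{lemma}\label{perron}
There is a compact set $\Omega\subset G$ with the following property. For every $\eps>0$ there are $E\subset\Omega$ with $|E|\lc\eps$ and, for each $t\ge t(\eps)$, a function $F\in\cS(G)$ such that
\begin{gather}
|F(\delta_tx)|\lc t^{-Q/p}(1+\|x\|)^{-Q-1},\label{Fsize}\\
\int_E|S_tF|^2dx\gc1,\qquad\sup_E|S_tF|\le C(\eps).\label{SFsize}
\end{gather}
The implicit constants are independent of $\eps$ and $t$.
\end{lemma}

\begin{proof}
Note that $d_1\ge2$. We regard the $z_\ell$ as points of $\R^2\times\{0\}\subset\R^{d_1}$. Choose a compact set $\Gamma_\ell$ in the interior of $\Delta_\ell\times[-1,1]^{d_1-2}$ which has at least half its measure and contains none of the points $z_{\ell'}-z_\ell$. Then $\sum_\ell|\Gamma_\ell|\gc1$. The set
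$$E=\bigcup_\ell(z_\ell+\Gamma_\ell)\times\{|u|\le1\}$$
has measure $O(\eps)$ and lies in a fixed compact set $\Omega$. On $E$ we have $|z-z_\ell|\ge c(\eps)>0$ for all $\ell$. For $(z,u)\in\Omega$ the points $u_\ell=u-\frac12[z_\ell,z]$ lie in a fixed compact set. We define $f_t$ with a function $\chi$, independent of $\eps$, whose support is so small that $\operatorname{Re}\check\chi>0$ on that set. Let $\fa,\phi$ be as in Lemma \ref{wkb} and $Y\phi=(Y_1\phi,\dots,Y_{d_1}\phi)$.

Let $\Theta_\ell$ be the radial projection of $\Gamma_\ell$ to $S^{d_1-1}$. The compact sets $\pm\Theta_\ell$ are pairwise disjoint. Fix a ball containing $S^{d_1-1}$ and the range of $Y\phi$. Approximating bump functions with disjoint supports uniformly on this ball, we find finite sums $b_\ell(\xi)=\sum_yc_{\ell,y}e^{i\inn y\xi}$ such that
$$|b_\ell|\ge\tfrac34\text{ on }\Theta_\ell,\qquad|b_\ell|\le\tfrac14\text{ on }-\Theta_\ell,\qquad\sum_\ell|b_\ell|\le2\text{ on the ball}.$$
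With signs $\epsilon_\ell=\pm1$ to be chosen, put
$$F(x)=t^{-Q/p}\sum_\ell\epsilon_\ell\sum_yc_{\ell,y}\,f_t\big((y/t,0)(-z_\ell,0)x\big).$$

Let $x_\ell=(-z_\ell/t,0)x$. Then $(y/t,0)(-z_\ell,0)\delta_tx=\delta_t((y/t^2,0)x_\ell)$, and
$$t^2\phi((y/t^2,0)x_\ell)=t^2\phi(x_\ell)+\inn y{Y\phi(x)}+O_\eps(t^{-1}).$$
By Lemma \ref{wkb},
$$t^{Q/p}F(\delta_tx)=\fa(x)\sum_\ell\epsilon_\ell e^{it^2\phi(x_\ell)}b_\ell(Y\phi(x))+O_\eps\big(t^{-1}(1+\|x\|)^{-Q-1}\big).$$
The main term is at most $2|\fa(x)|$ in modulus. So \eqref{Fsize} holds for large $t$, whatever the signs.

Since $S_t$ commutes with left translations, \eqref{Sft} and \eqref{exponent} give on $E$
$$S_tF(z,u)=c_\la\sum_\ell\epsilon_\ell\,\check\chi(u_\ell)\,I_\ell(z-z_\ell)+O_\eps(t^{-1}),$$
where $I_\ell(w)=t^{(d_1-1)/2}\int_{S^{d_1-1}}b_\ell(\theta)e^{it\inn w\theta}d\theta$. By stationary phase on the sphere, $I_\ell(z-z_\ell)=O_\eps(1)$ on $E$, which is the second part of \eqref{SFsize}. For $w\in\Gamma_\ell$ and large $t$ it also gives
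$$|I_\ell(w)|\ge\Big(\frac{2\pi}{|w|}\Big)^{\frac{d_1-1}2}\Big(\big|b_\ell(\tfrac w{|w|})\big|-\big|b_\ell(-\tfrac w{|w|})\big|\Big)-O_\eps(t^{-1})\gc1.$$
The average of $\int_E|S_tF|^2$ over all choices of signs is therefore $\gc\sum_\ell|\Gamma_\ell|\gc1$ for large $t$. Some choice gives the first part of \eqref{SFsize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{divthm}]
Let $E$, $F$ be as in Lemma \ref{perron}. As $q>2$,
$$1\lc\int_E|S_tF|^2\lc\eps^{1-2/q}\Big(\sup_{\gamma>0}\gamma^q\,|\{x\in E:|S_tF(x)|>\gamma\}|\Big)^{2/q}.$$
Given an integer $m\ge1$ we can thus choose $\eps_m$ so small that $|E|\le1$ and the following holds. For each $t\ge t(\eps_m)$ there is $\gamma>0$ for which $E'=\{x\in E:|S_tF|>\gamma\}$ satisfies $\gamma^q|E'|\ge2^mm^q$. With $c=m/\gamma$ we have
$$c\,|S_tF|>m\ \text{ on }E',\qquad c^q\le2^{-m}|E'|.$$
By \eqref{SFsize}, $\gamma\le C(\eps_m)$. So $|E'|$ has a positive lower bound independent of $t$.

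For $m=1,2,\dots$ in turn we repeat this with finitely many values of $t$, until the measures of the sets $E'$ belonging to $m$ add up to a number in $[1,2]$. Each new $t$ is taken at least twice the preceding one. We obtain sequences $t_n$, $F_n$, $c_n$, $E'_n\subset\Omega$ and $m_n\to\infty$ with
$$t_{n+1}\ge2t_n,\qquad\sum_nc_n^q<\infty,\qquad\sum_n|E'_n|=\infty,\qquad c_n|S_{t_n}F_n|>m_n\text{ on }E'_n.$$

Choose $\varrho_n\to\infty$ so slowly that $\sum_n\varrho_n^{-Q}|E'_n|=\infty$. Let $x_n$ be independent and uniformly distributed in $B_{\varrho_n}$. For fixed $x$ and large $n$, the probability that $x\in x_nE'_n$ is $|E'_n|/|B_{\varrho_n}|$. By the Borel--Cantelli lemma and Fubini's theorem we can fix the $x_n$ so that a.e.\ $x$ lies in infinitely many of the sets $x_nE'_n$.

With independent random signs $\epsilon_n$, let
$$f(x)=\sum_n\epsilon_nc_nF_n(x_n^{-1}x).$$
By \eqref{Fsize}, and \eqref{lacunary} with $V_n=t_n^Q$, the sum of the absolute values belongs to $L^\infty\cap L^{p,q}$. Hence so does $f$, and $S_t$ may be applied term by term.

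Fix $x$ lying in infinitely many $x_nE'_n$. For each such $n$, and any values of the other signs, at least one value of $\epsilon_n$ gives $|S_{t_n}f(x)|>m_n$. So the event $\limsup_n|S_{t_n}f(x)|=\infty$ has probability at least $1/2$. It is a tail event, because by (F1)
$$\sup_t\|S_tF_n\|_\infty\lc\|(1+L)^QF_n\|_2<\infty$$
for each $n$. Its probability is therefore $1$. By Fubini's theorem, almost every choice of signs gives a function whose means are unbounded at a.e.\ $x\in G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{crv} A. Carbery, J. L. Rubio de Francia, L. Vega, \emph{Almost everywhere summability of Fourier integrals}, J. London Math. Soc. 38 (1988), 513--524.

\bibitem{cdhly} P. Chen, X. T. Duong, D. He, S. Lee, L. Yan, \emph{Almost everywhere convergence of Bochner--Riesz means for the Hermite operators}, Adv. Math. 392 (2021); arXiv:2006.05689.

\bibitem{christ} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991), 73--81.

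\bibitem{falconer} K. J. Falconer, \emph{The geometry of fractal sets}, Cambridge Univ. Press, 1985.

\bibitem{fefferman} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem{folland} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975), 161--207.

\bibitem{fs} G. B. Folland, E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton Univ. Press, 1982.

\bibitem{gm} D. Gorges, D. M\"uller, \emph{Almost everywhere convergence of Bochner--Riesz means on the Heisenberg group and fractional integration on the dual}, Proc. London Math. Soc. 85 (2002), 139--167.

\bibitem{hz} W. Hebisch, J. Zienkiewicz, \emph{Multiplier theorem on generalized Heisenberg groups II}, Colloq. Math. 69 (1995), 29--36.

\bibitem{hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

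\bibitem{hm} A. D. Horwich, A. Martini, \emph{Almost everywhere convergence of Bochner--Riesz means on Heisenberg-type groups}, J. London Math. Soc. 103 (2021), 1066--1119.

\bibitem{hul} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984), 253--266.

\bibitem{jlr} E. Jeong, S. Lee, J. Ryu, \emph{Almost everywhere convergence of Bochner--Riesz means for the twisted Laplacian}, arXiv:2303.02679.

\bibitem{ls} S. Lee, A. Seeger, \emph{On radial Fourier multipliers and almost everywhere convergence}, J. London Math. Soc. 91 (2015), 105--126.

\bibitem{mantoiu} M. M\u antoiu, \emph{Resolvent estimates and smoothing for homogeneous operators on graded Lie groups}, arXiv:1608.07750.

\bibitem{martini} A. Martini, \emph{Analysis of joint spectral multipliers on Lie groups of polynomial growth}, Ann. Inst. Fourier 62 (2012), 1215--1263.

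\bibitem{mm} A. Martini, D. M\"uller, \emph{Spectral multipliers on $2$-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. 26 (2016), 680--702.

\bibitem{melrose} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, in: Hyperbolic equations and related topics (Katata/Kyoto, 1984), Academic Press, 1986, 181--192.

\bibitem{mnss} D. M\"uller, L. Niedorf, A. Seeger, B. Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

\bibitem{niedorf} L. Niedorf, \emph{Spectral multipliers on M\'etivier groups}, Studia Math. (2025); arXiv:2412.07920.

\bibitem{singh} J. Singh, \emph{Stein's square function associated with the Bochner--Riesz means on M\'etivier groups and its applications}, arXiv:2604.27931.

\bibitem{stein} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961), 140--170.

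\end{thebibliography}
\end{document}
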